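# Triangular crystallisation of a dilute dipolar condensate: a proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, at low areal density, the ground state of a dipolar condensate in a thick slab consists of droplets of equal atom number with triangular order. The proof treats the full three-dimensional Gross-Pitaevskii energy, stabilised by either a three-body interaction or quantum fluctuations, and uses no ansatz. We determine the energy to the order that selects the lattice. The number of droplets is linear in the atom number, and the superfluid fraction tends to zero.

---

A dysprosium condensate quenched to dominant dipolar interactions breaks into a triangular array of droplets, whose number grows linearly with the atom number [1]. Bisset and Blakie [2], and independently Xi and Saito [3], reproduced this in simulations with a repulsive three-body term. The stabilising mechanism in dysprosium was later identified as the Lee-Huang-Yang (LHY) correction [4]. Droplet crystals and supersolids have since been studied extensively [5], and their ground-state phase diagrams have been obtained numerically and variationally [6]. Here we show, for both mechanisms, that the triangular droplet crystal is asymptotically optimal among *all* states.

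To our knowledge no such result was available. Single self-bound droplets are known to exist [7]. Translation symmetry breaking has been proved for a class of nonlocal Gross-Pitaevskii models, without identifying the lattice [8]. The closest analogue of our energy expansion is that of Frank, Lewin and Seiringer for dilute nuclear matter [9]. For point particles the triangular lattice was recently proved universally optimal [10], and crystallisation results for planar models have followed [11].

These results do not show that a dipolar condensate reduces to repelling point particles. The dipole-dipole interaction changes sign, so the elongated droplets could bind into staggered chains or merge into stripes. Our main new step excludes this, by cutting the condensate along random lines on all length scales at once.

We consider dipoles polarised along $z$, with energy

$$E=\int\Big[\frac{\hbar^2|\nabla\psi|^2}{2m}+V_{\rm trap}|\psi|^2+\frac g2|\psi|^4+\mathcal U\Big]+\frac12\iint U_{dd}(\mathbf r-\mathbf r')|\psi(\mathbf r)|^2|\psi(\mathbf r')|^2 .$$

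Here $\hat U_{dd}=g_{dd}(3k_z^2/|\mathbf k|^2-1)$ and $g_{dd}>g$. The stabilising term $\mathcal U$ is a positive multiple of $|\psi|^6$ (as in [2], without loss) or of $|\psi|^5$ (LHY).

Let $-\epsilon_0$ be the minimum over the density of $[\frac12(g-g_{dd})|\psi|^4+\mathcal U]/|\psi|^2$. We take the minimising density, $\epsilon_0$ and $\hbar/\sqrt{2m\epsilon_0}$ as units, and add $\epsilon_0$ per atom. With $\rho=|u|^2$ and $N=\int\rho$, the energy becomes

$$F[u]=\int\mathsf e+\gamma D(\rho),\qquad \mathsf e=|\nabla u|^2+W(\rho)+V\rho,$$

$$D(\rho)=\langle\rho,K\rho\rangle=\int\frac{k_z^2}{|\mathbf k|^2}|\hat\rho|^2\frac{d^3k}{(2\pi)^3}.$$

In the three-body case $W=\rho(1-\rho)^2$ and $\gamma=6g_{dd}/(g_{dd}-g)$. In the LHY case $W=\rho(1-3\rho+2\rho^{3/2})$ and $\gamma=9g_{dd}/(g_{dd}-g)$.

The gas occupies the slab $|z|<L/2$, and $u$ vanishes on the walls. Define

$$\tau=4\sqrt\pi\int_0^1\!\sqrt{W(s^2)}\,ds,\quad \Lambda=\tfrac13\ln L,\quad R^3=\frac{2\pi\tau L^2}{\gamma\Lambda},\quad \lambda_0=\frac\tau R,\quad m_0=R^2L .$$

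These satisfy

$$\ln(L/R)=(1+o(1))\Lambda,\qquad \gamma m_0/L^3=2\pi\lambda_0/\Lambda. \tag{1}$$

We take $V=\beta\lambda_0(z/L)^2$ with fixed $\beta\ge0$, which is a box or a weak harmonic trap closed by walls. Put

$$\lambda_*=\inf_{u\ne0}F[u]/N[u],\qquad G=F-\lambda_*N\ge0,\qquad Q_\ell=[-\ell,\ell]^2 .$$

Let $\triangle$ be the triangular lattice of unit spacing, and $\zeta=\sum_{v\in\triangle\setminus0}|v|^{-3}\approx11.03$.

**Theorem.** *For either $W$, and any $\gamma>0$ and $\beta\ge0$, there is an $L_0$ such that the following holds for each fixed $L\ge L_0$.*

*(i) The infimum $\lambda_*$ is attained by finite, exponentially localised droplets. Their atom numbers have a maximum $m_*$, of order $m_0\asymp L^{7/3}(\ln L)^{-2/3}$.*

*(ii) Confine $N$ atoms to $Q_\ell$. Let $n=N/4\ell^2\to0$ with $Nn^{3/2}\to\infty$, and put $d=(2m_*/\sqrt3\,n)^{1/2}$. Then*

$$\frac{\min F}{N}=\lambda_*+(1+o(1))\,\frac{\gamma\,\zeta\,m_*}{4\pi d^3}. \tag{2}$$

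*(iii) For any states with the energy (2), all but $o(N)$ atoms lie in $(1+o(1))N/m_*$ disjoint columns of radius $o(d)$. All but a vanishing fraction of these hold $(1+o(1))m_*$ atoms and have six neighbours forming, up to $o(d)$, a regular hexagon of side $d$.*

We may take $u\ge0$. Write $\mathbf r=(x,z)$ and $\sigma(x)=\int\rho\,dz$. For $\Omega\subset\mathbb R^2$, $\int_\Omega$ is the integral over the column above $\Omega$, $M(\Omega)=\int_\Omega\rho$ is its mass, and $\rho_\Omega=1_\Omega\rho$. Constants $c,C$ depend only on $W,\gamma,\beta$. Up to Lemma 5, $o(1)$ refers to $L\to\infty$ unless stated otherwise.

For every $\eta>0$ we have $\rho^2\le\eta W+C_\eta\rho$, and $\rho\le C_\eta W$ when $|\sqrt\rho-1|\ge\eta$. Also $W(t\rho)\le C(\rho+W(\rho))$ for $t\le1$. Hence a horizontal cutoff with $|\nabla\chi|\le1$ and transition region $\Gamma$ raises $\int\mathsf e$ by at most $C\int_\Gamma(\mathsf e+\rho)$.

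The form $D$ satisfies $0\le D(\rho)\le\|\rho\|_2^2$. Away from the origin $K=(|x|^2-2z^2)/4\pi|\mathbf r|^5$, so

$$\max\big(\tfrac14,\,1-5L^2/|x|^2\big)\le4\pi|x|^3K\le1\qquad(|x|\ge2L,\ |z|\le L). \tag{3}$$

Fourier transforming in $z$ alone gives

$$D(\rho)=\int\frac{k^2dk}{(2\pi)^2}\iint K_0(|k||x-x'|)\,\hat\rho(x,k)\overline{\hat\rho(x',k)}\,dx\,dx', \tag{4}$$

where $K_0$ is the modified Bessel function.

We first determine the droplets to leading order. They are needles of radius $\sim R$, with a profile governed by

$$J[a]=\int_I\big(\sqrt a+a'^2+\beta t^2a\big)dt,\qquad 0\le a\in H^1_0(I),\quad I=[-\tfrac12,\tfrac12].$$

This type of reduction, and its scaling, are known for magnetic domains [12]. Let $\lambda_1=\inf J[a]/\int a$, and let $\mathcal M$ be the set of minimisers.

**Lemma 1.** *(a) $\mathcal M$ is non-empty and compact in $H^1$. Its elements are even and non-increasing in $|t|$, and $\int a'b'>0$ for $a,b\in\mathcal M$.*

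*(b) Along a sequence $R\to\infty$, let $s,b\ge0$ on $I$ obey $b\le(1+\eta)s^2+C_\eta s/R$ for all $\eta>0$. Let $0\le\bar a\in H^1(\mathbb R)$ have integral $M>0$, and suppose*

$$\|b-\bar a\|_1=o(M),\qquad \mathcal J:=\int_I(s+\beta t^2b)+\|\bar a'\|_2^2\le(\lambda_1+o(1))M .$$

*Then $\mathcal J/M\to\lambda_1$. Along a subsequence, $\bar a\to a\in\mathcal M$ in $L^1$ and $\liminf\int(s+\beta t^2b)\ge\int(\sqrt a+\beta t^2a)$.*

*Proof.* In (b), the Gagliardo-Nirenberg inequality gives $\|\bar a\|_\infty^3\le CM\|\bar a'\|_2^2\le CM^2$. Almost all the mass lies in $I$, so $M\le2\|\bar a\|_\infty$ and hence $M\le C$. The set $\{b\le2\|\bar a\|_\infty\}$ carries at least $M/2$ of $b$, and $s\ge c\min(Rb,\sqrt b)$. Thus $\mathcal J/M\ge c\min(R,M^{-1/3})$, and $M\ge c$.

Along a subsequence $\bar a$ therefore converges weakly in $H^1$ and strongly in $L^1$ to some non-zero $a\in H_0^1(I)$, and $b\to a$ almost everywhere. Then $\liminf s\ge\sqrt a$, and lower semicontinuity proves (b). Taking $b=\bar a=s^2$ gives existence in (a). It also gives compactness, since each term of $J$ must converge.

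For $\beta>0$, symmetric rearrangement strictly lowers $J[a]$ unless $a$ is already even and non-increasing in $|t|$. For $\beta=0$, each component of $\{a>0\}$ carries a minimiser, and stretching a short component would lower the quotient. So $a>0$ inside $I$. The equation $2a''=1/(2\sqrt a)+\beta t^2-\lambda_1$ is then autonomous, so $a$ is symmetric about every critical point, and $0$ is the only one.

In both cases $a$ is analytic and non-constant near $0$. Hence $a'<0$ for small $t>0$, which gives $\int a'b'>0$. ∎

We localise by random averaging, in the spirit of [13]. Take the isotropic Poisson line process that misses a convex set of perimeter $P$ with probability $e^{-qP/2}$. Two points at distance $s$ then lie in the same cell $\Omega_j$ with probability $e^{-qs}$. Put $\chi_j=\min(1,\mathrm{dist}(x,\Omega_j^c))$. The unit neighbourhood $\Gamma$ of the lines satisfies $\mathbb E\int_\Gamma(\mathsf e+\rho)\le\pi q(F+N)$. Set

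$$q_1=\frac1{R\Lambda^2},\qquad q_2=\frac\Lambda L,\qquad \mathcal N=\frac N{m_0},\qquad a_\Omega(t)=R^{-2}\!\int\rho_\Omega(x,Lt)\,dx .$$

**Lemma 2.** *We have $\lambda_*=(\lambda_1+o(1))\lambda_0$. If $F[u]\le(\lambda_1+o(1))\lambda_0N$, there are disjoint cells $\Omega_j$ of diameter $o(L)$, holding all but $o(N)$ atoms, and $a_j\in\mathcal M$, such that*

$$\sup_j\|a_{\Omega_j}-a_j\|_1=o(1),\qquad \gamma D(\rho)\le\lambda_0m_0\Big(\sum_j\|a_j'\|_2^2+o(\mathcal N)\Big). \tag{5}$$

*Proof.* For the upper bound take $a$ with $\sqrt a\in C_c^\infty$ inside $I$; such functions are dense. Put $u=\vartheta\big(R\sqrt{a(z/L)/\pi}-|x|\big)$. Here $\vartheta$ rises from $0$ to $1$ on a fixed interval starting at $0$, with $\int[\vartheta'^2+W(\vartheta^2)]$ arbitrarily close to its infimum $\tau/2\sqrt\pi$. Then $\mathcal N\to\int a$, and $\int\mathsf e/\lambda_0m_0$ is asymptotically at most $\int(\sqrt a+\beta t^2a)$, up to an arbitrarily small error.

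The term $D$ is the Coulomb energy $\iint\partial_z\rho\,\partial_{z'}\rho/4\pi|\mathbf r-\mathbf r'|$. The charge $\partial_z\rho$ is $O(R/L)$ on a surface layer of bounded thickness, and its line density is $(R^2/L)a'+O(R/L)$. Pairs with $|z-z'|<R$ contribute $O(R^4/L)$. For the other pairs, replacing $|\mathbf r-\mathbf r'|$ by $|z-z'|$ costs $O(R^4/L)$. Hence $D=(R^4/2\pi L)[\ln(L/R)\int a'^2+O(1)]$, and (1) gives $\lambda_*\le(\lambda_1+o(1))\lambda_0$.

For the lower bound we first show that $\rho$ varies slowly in $z$, by an interpolation of the kind used in [14]. Fix an even Schwartz probability density $\mathsf g$ whose transform is supported in $[-1,1]$. A bar denotes convolution in $z$ with $q_2\mathsf g(q_2z)$. We claim that

$$\|\rho-\bar\rho\|_1=o(N). \tag{6}$$

Let $v\in[0,1]$ be the normalised primitive of $\sqrt{W(s^2)}$, evaluated at $\min(u,1)$. Then $\|\nabla v\|_1\le CF\le CN/R$. Since $\int W=o(N)$, the quantities $\|\rho-v\|_1$, $\|\rho-v\|_2^2$ and $\int v(1-v)$ are all $o(N)$. Moreover

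$$\|v-\bar v\|_1\le2\int v(1-\bar v)=o(N)+2\int\big[1-\hat{\mathsf g}(k_z/q_2)\big]|\hat v|^2\frac{d^3k}{(2\pi)^3}.$$

Frequencies $|\mathbf k|>B/R$ contribute at most $C(R/B)\|\nabla v\|_1\le CN/B$. The others contribute at most $C(B/Rq_2)^2D(\rho)+o(N)\le CB^2N/\Lambda+o(N)$. Letting $B\to\infty$ slowly proves (6).

Next consider a function $v\ge0$ on a horizontal slice, with mass $A$ and energy $S=\int(|\nabla_xv|^2+W(v^2))dx$. As in [15], the coarea formula and the isoperimetric inequality give $S\ge(\tau-C\eta)|\{v>1-\eta\}|^{1/2}$. Also $A\le(1+\eta)^2|\{v>1-\eta\}|+C_\eta S$. After renaming $\eta$, this yields $A\le(1+\eta)S^2/\tau^2+C_\eta S$.

Draw $q$ from $[q_2,q_1]$ with density proportional to $1/q$, and then draw the lines. Let $\tau Rs_j(t)$ and $R^2b_j(t)$ be the slice energy and slice mass of $\chi_ju$ at height $Lt$. They satisfy the first hypothesis of Lemma 1(b). Let $\bar a_j$ be the smoothed $a_{\Omega_j}$, with integral $M_j$.

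Insert $K_0(|k|s)=\int_{|k|}^\infty e^{-qs}(q^2-k^2)^{-1/2}dq$ into (4). Each $e^{-qs}$ is positive definite, so we may keep only $|k|\le q_2\le q\le q_1$ and replace the weight by $1/q$. Since $\ln(q_1/q_2)=(1+o(1))\Lambda$,

$$\gamma D\ge(1-o(1))\lambda_0m_0\,\mathbb E\sum_j\|\bar a_j'\|_2^2 .$$

The cutoffs cost $O(q_1N)=o(\lambda_0N)$ on average. Therefore $\mathbb E\sum_j\mathcal J_j\le F/\lambda_0m_0+o(\mathcal N)$.

By (6), the mean of $\sum_j(\|b_j-\bar a_j\|_1+\|a_{\Omega_j}-\bar a_j\|_1)$ is $o(\mathcal N)$. Cells of diameter above $L\Lambda^{-1/2}$ hold $o(N)$ atoms on average. Markov's inequality gives one realisation in which these errors and the cutoff cost are small, and the bound on $\sum_j\mathcal J_j$ holds.

Discard the large cells and those whose $L^1$ errors are not $o(M_j)$. By Lemma 1(b) the rest obey $\mathcal J_j\ge(\lambda_1-o(1))M_j$, which gives the lower bound on $\lambda_*$. It follows that cells with $\mathcal J_j\le(\lambda_1+o(1))M_j$ hold all but $o(N)$ atoms. For these, Lemma 1(b) supplies the $a_j$ and gives

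$$\int\mathsf e\ge\lambda_0m_0\sum_j\int(\sqrt{a_j}+\beta t^2a_j)-o(\lambda_0N).$$

Subtracting this from $F$ and using $J[a_j]=\lambda_1\int a_j$ proves (5). ∎

Every cell in Lemma 2 holds at least $cm_0$ atoms. Arguing by contradiction, there is a $\delta\in(0,1)$ such that, for large $L$,

$$F[v]\ge(1+\delta)\lambda_*N[v]\qquad\text{whenever }N[v]\le\delta m_0. \tag{7}$$

Needles at distance $L$ interact with an energy smaller than their own by a factor $1/\Lambda$, so Lemma 2 cannot exclude chains. The next lemma resolves this order.

**Lemma 3.** *If $L$ is large and $G[u]\le\lambda_0N/\Lambda^2$, then after a horizontal translation*

$$cm_0\le M(Q_L)\le Cm_0,\qquad M(Q_{100L}\setminus Q_L)\le\delta m_0/2 .$$

*Proof.* Let $D_q\ge0$ be (4) with the extra factor $e^{-q|x-x'|}$. Each $\chi_j^2$ is an average of indicators of the shrunken cells $\{\mathrm{dist}(x,\Omega_j^c)>t\}$. Two points at distance $s$ share a shrunken cell with probability $e^{-q(s+\pi t)}$. Convexity of $D$ thus gives $\mathbb E\sum_jD(\chi_j^2\rho)\le D_q$. Applying $F\ge\lambda_*N$ to every $\chi_ju$, we find

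$$\gamma(D-D_q)\le G+Cq(F+N)\le C\lambda_0N/\Lambda^2\qquad(q\le q_1). \tag{8}$$

We average this over $q$ with a specially chosen weight. The function $e^sK_0(s)=\int_0^\infty e^{-t}I_0(t)(s+t)^{-1}dt$ is a Stieltjes function. The reciprocal of a non-zero Stieltjes function is a Bernstein function [16]. Hence

$$\varphi(s):=\frac1{1+e^sK_0(s)}=\int(1-e^{-qs})\,\nu(dq),$$

where $\nu$ is a probability measure because $\varphi(0)=0$ and $\varphi(\infty)=1$. Its tail obeys

$$\nu(q>Lq_1)\le\frac{\varphi(\Lambda/Lq_1)}{1-e^{-\Lambda}}=\frac{1+o(1)}\Lambda .$$

Measure lengths in units of $L$, with coordinates $(X,t)$, and let $\varrho$ be the mass distribution in units of $m_0$. Integrate $D-D_{q/L}$ against $\nu$. Use (8) for $q\le Lq_1$, and $D-D_{q/L}\le D$ otherwise. With (1) and (5), this gives

$$\int k^2H(k)\frac{dk}{2\pi}\le\sum_j\|a_j'\|_2^2+o(\mathcal N), \tag{9}$$

where

$$H(k)=\iint h_k(|X-X'|)\cos k(t-t')\,d\varrho\,d\varrho,\qquad h_k(s)=K_0(|k|s)\varphi(s).$$

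Note that $h_k(0)=1$ and $0\le h_k\le1+\ln_+(1/|k|)$.

The purpose of this choice is that **$H(k)\ge0$ for every $k$ and every positive measure in the slab**. For $|k|\le1$ the integrand is positive. For $|k|>1$, write

$$h_k(s)=\frac{K_0(|k|s)}{K_0(s)}\,e^{-s}\big(1-\varphi(s)\big).$$

The first factor equals $\mathbb E\,e^{-s^2\mathcal T/2}$, where $\mathcal T$ is the time planar Brownian motion takes to reach radius $1$ from radius $|k|$ [17]. The rest is a mixture of exponentials. So $h_k$ is positive definite on $\mathbb R^2$.

Mark a point $X_j$ in each cell of Lemma 2, and let $n_\square$ count the marks in a square of the unit grid. Keeping only $|k|\le1$ in (9) gives $\sum n_\square^2\le C\mathcal N$. Consequently $\sum_{i\ge0}2^i\sum_{n_\square>2^i}n_\square\le C\mathcal N$. Given $\eta>0$, there is thus a threshold $Y$, bounded in terms of $\eta$, with $Y\sum_{n_\square>Y}n_\square\le\eta\mathcal N$.

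Retain the cells marked in squares with $n_\square\le Y$, and let $\varrho'$ be their mass distribution. The remainder $\varrho''\ge0$ has mass at most $(C\eta/Y+o(1))\mathcal N$.

Since $H\ge0$, we may insert $e^{-k^2/B^2}$ on the left of (9). The resulting form has a continuous kernel bounded by $C_B(1+|X|)^{-3}$. Its $\varrho''\varrho''$ part is non-negative, and its mixed part is at least $-(C_B\eta+o(1))\mathcal N$. By (5) and the bound $n_\square\le Y$, its $\varrho'\varrho'$ part is $\sum_{i,j}p_B(|X_i-X_j|;a_i,a_j)+o(\mathcal N)$. The sum runs over retained cells, and

$$p_B(s;a,b)=\int k^2e^{-k^2/B^2}h_k(s)\,\hat a\,\hat b\,\frac{dk}{2\pi}.$$

Let $\tilde a,\tilde b$ be the profiles smoothed with the multiplier $e^{-k^2/2B^2}$. They remain even and non-increasing in $|t|$. Since $K_0(|k|s)$ is the transform of $1/(2\sqrt{s^2+t^2})$,

$$p_B=\varphi(s)\int_0^\infty\!\!\!\int_0^\infty\tilde a'(t)\tilde b'(t')\Big[\frac1{\sqrt{s^2+(t-t')^2}}-\frac1{\sqrt{s^2+(t+t')^2}}\Big]dt\,dt'>0 .$$

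At $s=0$ we have $p_B=\int\tilde a'\tilde b'>0$. The function $p_B$ is jointly continuous in $(1/B,s,a,b)$, including at $1/B=0$. By compactness of $\mathcal M$, $p_B\ge c$ for $s\le400$ and $B\ge1$, and $p_B(0;a,a)\to\|a'\|_2^2$ uniformly as $B\to\infty$.

The diagonal terms therefore cancel the right side of (9). The number of retained pairs within distance $400$ is at most $C(\varepsilon_B+C_B\eta+o(1))\mathcal N$, where $\varepsilon_B\to0$.

Take $B$ large, then $\eta$ small, then $L$ large. At least $c\mathcal N$ retained marks then have no other retained mark within distance $400$. The squares of half-side $100$ about them are disjoint, so one of them contains at most $\delta/2$ of $\varrho''$. We centre on that mark. ∎

To make this isolation exact, we need the dipolar cost of a sharp cut.

**Lemma 4.** *Let $\rho\ge0$ have mass $M$. Let $Q$ be a random axis-parallel rectangle whose four side positions are independent, with densities at most $1/w$. For $0<y\le1$,*

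$$\mathbb E\,|\langle\rho_Q,K\rho_{Q^c}\rangle|\le C\big[yD(\rho)+M^2/(y^2w^3)\big].$$

*Proof.* Fourier transform in $(x_2,z)$ and put $\kappa^2=k_2^2+k_z^2$. The kernel becomes $k_z^2e^{-\kappa|x_1-x_1'|}/2\kappa$, which factorises across the line $x_1=t$. Densities on opposite sides therefore obey $|\langle\rho,K\rho'\rangle|\le\|\rho\|_t\|\rho'\|_t$, where

$$\|\rho\|_t^2=\int\frac{k_z^2}{2\kappa}\Big|\int e^{-\kappa|x_1-t|}\hat\rho\,dx_1\Big|^2\frac{dk_2\,dk_z}{(2\pi)^2}.$$

Plancherel's theorem in $t$ gives, for either half-plane $\Pi_t$ and any $s>0$,

$$\int\|\rho_{\Pi_t}\|_t^2\,dt=\int\frac{k_z^2|\hat\rho|^2}{2\kappa|\mathbf k|^2}\frac{d^3k}{(2\pi)^3}\le\frac s2D(\rho)+\frac{CM^2}{s^2}. \tag{10}$$

The last step uses $|\hat\rho|\le M$ where $\kappa<1/s$.

Taking $s=w$ shows that one random cut raises the mean of $D$ to at most $2D+CM^2/w^3$. So $\rho$ cut by any subset of the four sides has mean $D$ at most $C(D+M^2/w^3)$. Now split $\rho_{Q^c}$ into the four pieces removed by successive cuts. Each is separated from $\rho_Q$ by one side. Applying (10) to that side with $s=yw$, conditionally on the other three, proves the claim. ∎

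We now show that only one droplet survives, even if part of the long-range repulsion is subtracted. The method is a cutting argument of the type used for liquid drops [18]. Fix $0<\theta<1$, and let $f$ be radial with

$$0\le f(x)\le\frac{1-\theta}{4\pi\max(|x|,r)^3}.$$

**Lemma 5.** *There is an $L_0$, independent of $\theta$, with the following property. For $L\ge L_0$ and $\ell\ge r\ge r_0(L,\theta)$, the quotient $(F-\gamma\langle\sigma,f*\sigma\rangle)/N$ has a minimiser among states supported in $Q_\ell$. After a translation, every minimiser obeys*

$$cm_0\le N\le Cm_0,\qquad \int_{Q_t^c}(\mathsf e+\rho)\le Cm_0e^{-t/L}\quad(t\ge100L). \tag{11}$$

*The same bounds hold for any minimiser of $F/N$ in the whole slab.*

*Proof.* Young's inequality gives $\langle\sigma,f*\sigma\rangle\le C(L/r)(F+N)$. So the infimum $\lambda$ tends to $\lambda_*$ as $r\to\infty$. Along a minimising sequence, $N$ is bounded below by (7) and above by the growth of $W$. Rellich's theorem gives a minimiser $u$, and Lemma 3 applies to it for large $r$. We centre as in that lemma.

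Put $G_f=F-\gamma\langle\sigma,f*\sigma\rangle-\lambda N$. Then $G_f[u]=0$, and $G_f\ge0$ on all cutoffs of $u$. By (3), for large $r$ and $|x|\ge2L$,

$$K-f\ge c\,\theta'/|x|^3, \tag{12}$$

with $\theta'=1$ for $|x|\le r/2$ and $\theta'=\theta$ otherwise.

We first need a crude local bound. Let $S=\sup_x\int_{x+Q_L}(\mathsf e+\rho)<\infty$. Remove from $u$ a square about $x$ of half-side between $L$ and $2L$, chosen to minimise the cutoff cost. By (12), its interaction with the mass outside $x+Q_{5L}$ is repulsive. Minimality gives

$$\int_{x+Q_L}(\mathsf e+\rho)\le C\int_{x+Q_{5L}}(\rho+\rho^2)+\frac{CS}L .$$

Since $\rho+\rho^2\le\eta W+C_\eta$, we conclude that $S\le CL^3$.

Define

$$T_*=\sup\{T:M(Q_T\setminus Q_L)\le\delta m_0\}\ge100L,\qquad w=L\Lambda^{-1/4},$$

and fix a finite $T\in[100L,T_*]$. A *frame* is the difference of two nested axis-parallel rectangles. Consider a frame with

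$$Q_{3T/4}\setminus Q_{T/4}\subset\Omega\subset Q_{T-2L}\setminus Q_L,$$

and put $F(\Omega)=\int_\Omega\mathsf e+\gamma D(\rho_\Omega)$ and $\mathcal E(\Omega)=F(\Omega)+\lambda_0M(\Omega)$.

Move each of its eight sides into $\Omega$ by independent amounts uniform on $[2w,3w]$. Let $\Omega_t$ be the new frame enlarged by $t$, where $t\in[0,1]$ is random with density $2t$. The cutoff $\chi=\min(1,\mathrm{dist}_\infty(x,\Omega_0))$ satisfies $\chi^2=\mathbb E_t1_{\Omega_t^c}$.

Compare $\chi u$ with $u$. By (12), the mass outside $Q_T$ repels what is removed. The mass in $Q_T\setminus\Omega$ is at most $Cm_0$ and lies at distance at least $w$ from $\Omega_t$. Also $f\le Cw^{-3}$. Convexity of $D$ then gives

$$\begin{aligned}\mathbb E\,G_f[\chi u]\le{}&-\mathbb E\big[F(\Omega_t)-\lambda M(\Omega_t)\big]+2\gamma\,\mathbb E\,|\langle\rho_{\Omega_t},K\rho_{\Omega\setminus\Omega_t}\rangle|\\&+\frac{C\gamma m_0M(\Omega)}{w^3}+\frac Cw\int_\Omega(\mathsf e+\rho).\end{aligned}$$

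Apply (7) to $u$ cut off inside $\Omega_t$, using $D(\rho-\rho')\le(1+\eta)D(\rho)+C_\eta\|\rho'\|_2^2$ with $\eta=\delta/2$. This shows that $F(\Omega_t)-\lambda M(\Omega_t)\ge c\,\mathcal E(\Omega_t)$, up to a cutoff cost whose mean is bounded by the last term above.

For the cross term, apply Lemma 4 to $\rho_\Omega$, once for each of the two rectangles. The interaction between the inner and outer leftovers is $O(M(\Omega)^2/w^3)$. By (1), $\gamma m_0/w^3=2\pi\lambda_0\Lambda^{-1/4}$ and $1/\lambda_0w\le L^{-1/4}$. Hence, for some realisation,

$$\mathcal E(\Omega_t)+G_f[\chi u]\le C\big[(y+L^{-1/4})\,\mathcal E(\Omega)+y^{-2}\Lambda^{-1/4}\lambda_0M(\Omega)\big]. \tag{13}$$

Put $\varepsilon=\mathcal E(\Omega)/\lambda_0m_0$, so that $M(\Omega)\le m_0\min(\varepsilon,1)$. For a small constant $y$ and large $L$, (13) at least halves $\varepsilon$. For $\varepsilon\ge1$, the choice $y=\varepsilon^{-1/3}$ reduces it to $C(\varepsilon^{2/3}+L^{-1/4}\varepsilon)$.

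Start from $Q_{T-2L}\setminus Q_L$, where $S\le CL^3$ gives $\varepsilon\le T^2$. We may take $\lfloor T/40w\rfloor$ steps without entering $Q_{3T/4}\setminus Q_{T/4}$. After $O(\ln\Lambda+\ln T/\ln L)=o(T/w)$ steps we have $\varepsilon\le C$, and each further step halves it. The last two frames and the last cutoff thus obey

$$\mathcal E+G_f[\chi u]\le\lambda_0m_0e^{-cT/w}. \tag{14}$$

Suppose $T_*<\infty$, and take $T=T_*$. Using (14) for $T,T/2,\dots$ together with Lemma 3 gives $M(Q_{3T/4}\setminus Q_L)\le3\delta m_0/4$. So $Q_T\setminus Q_{3T/4}$ holds at least $\delta m_0/4$ atoms.

The state $\chi u$ consists of an inner and an outer piece, at least $T/2$ apart. Each has $G_f\ge0$ and at least $cm_0$ atoms in $Q_T$. Therefore (12) and (14) give

$$c\,\theta'\,\Lambda^{-1}(L/T)^3\le\exp(-c\Lambda^{1/4}T/L).$$

If $T\le r/6$, then $\theta'=1$ and this is false for large $L$. If $T>r/6$, it is false for large $r$. Hence $T_*=\infty$, and (14) gives (11). The argument is unchanged for $f=0$ and $\ell=\infty$. ∎

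From now on $L\ge L_0$ is fixed. As $r\to\infty$, the minimisers of Lemma 5 are bounded in $H^1$ and uniformly localised. Subsequences converge in $L^2\cap L^4$ to minimisers of $F/N$. The set of these is compact up to translation for the same reason. This proves part (i), and shows that the perturbed minimisers have $N\le m_*+o(1)$.

For such a minimiser $u$ we have $\lambda\ge\lambda_*-\gamma\langle\sigma_u,f*\sigma_u\rangle/N[u]$. Apply this with $f=(1-\theta)1_{|x|>r}/4\pi|x|^3$, using (11), and then with $f=1_{|x|\le r}/8\pi r^3$. As $r\to\infty$, uniformly over all states of bounded horizontal support,

$$G\ge\frac{(1-\theta)\gamma}{4\pi}\iint_{|x-x'|>r}\frac{\sigma(x)\sigma(x')}{|x-x'|^3}-o(r^{-3})N, \tag{15}$$

$$G\ge\frac\gamma{8\pi r^3}\Big[\iint_{|x-x'|\le r}\sigma(x)\sigma(x')-(m_*+o(1))N\Big]. \tag{16}$$

These inequalities reduce the condensate to repelling particles of mass at most $m_*$.

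We turn to the lattice, with $o(1)$ now referring to the limit in (ii). For the upper bound, cut off a droplet of mass $m_*$ at radius $d/3$ and renormalise it. By (11), it has $G=O(e^{-cd/L})$. Place $\lfloor N/m_*\rfloor$ copies on a triangular lattice of spacing $(1-o(1))d$ in $Q_\ell$. Put the remaining atoms in one more copy of reduced amplitude, at cost $O(1)=o(N/d^3)$. Then (3) and (11) give the upper bound in (2).

The lower bound uses the linear programming method [19] and the following result of [10], rescaled to unit spacing.

> For every $\alpha>0$ there is a real radial Schwartz function $\Phi_\alpha\le e^{-\alpha|x|^2}$ on $\mathbb R^2$ with $\hat\Phi_\alpha\ge0$. It equals the Gaussian on $\triangle\setminus0$, and $\hat\Phi_\alpha$ vanishes at the non-zero points of the dual lattice.

Poisson summation gives

$$\frac2{\sqrt3}\int\Phi_\alpha=\Phi_\alpha(0)+\sum_{v\in\triangle\setminus0}e^{-\alpha|v|^2}.$$

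Here $\Phi_\alpha(0)>0$, because $\hat\Phi_\alpha$ is non-negative and non-zero.

Take states with $\zeta_u:=4\pi d^3G[u]/\gamma m_*N\le\zeta+o(1)$. Let $\mu_u$ be the distribution of $|x-x'|/d$ under the measure $\sigma(x)\sigma(x')\,dx\,dx'/m_*N$. With $r=\varepsilon d$, (15) and (16) read

$$(1-\theta)\int_{s>\varepsilon}s^{-3}d\mu_u\le\zeta_u+o(1),\qquad \mu_u([0,\varepsilon])\le1+2\varepsilon^3\zeta_u+o(1).$$

Pass to a subsequence on which $\zeta_u$ converges and $\mu_u\to\mu$ vaguely. Then

$$\mu(\{0\})\le1,\qquad \int_{s>0}s^{-3}d\mu\le\lim\zeta_u .$$

The first of the bounds on $\mu_u$ also allows Schwartz functions to pass to the limit.

In units of $d$ and $m_*$, the column density has mean $2/\sqrt3$ on a square whose side diverges. Subtract this mean on a slightly larger square, and apply $\hat\Phi_\alpha\ge0$ to the difference. This gives $\int\Phi_\alpha\,d\mu\ge(2/\sqrt3)\int\Phi_\alpha$, and so

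$$\int_{s>0}e^{-\alpha s^2}d\mu\ge\sum_{v\in\triangle\setminus0}e^{-\alpha|v|^2}+\Phi_\alpha(0)\big(1-\mu(\{0\})\big). \tag{17}$$

Integrating against $\sqrt\alpha\,d\alpha/\Gamma(3/2)$ yields $\lim\zeta_u\ge\zeta$. This proves (ii).

Equality must then hold in (17) for almost every $\alpha$, with $\mu(\{0\})=1$ (compare [20] for periodic point sets). Uniqueness of the Laplace transform identifies every subsequential limit:

$$\mu_u\to\sum_{v\in\triangle}\delta_{|v|}. \tag{18}$$

To deduce (iii), keep the units $d$ and $m_*$, and put $Z=N/m_*$. Call $x$ *regular* if the disc of radius $\varepsilon$ about $x$ has mass above $\varepsilon^3$, while the annulus $\varepsilon\le|x'-x|\le1-\varepsilon$ has mass below $\varepsilon^3$. Covering the box by squares of side $\varepsilon/2$ shows that the first condition fails on mass $O(\varepsilon Z)$. By (18), the second fails on mass $o(Z)$.

Two regular points cannot be at a distance between $2\varepsilon$ and $1-2\varepsilon$. Let $\varepsilon\to0$ slowly. The regular points then form clusters of diameter $o(1)$, separated by at least $1-o(1)$. Their masses obey $\sum m_j=(1-o(1))Z$ and, by (18), $\sum m_j^2\le(1+o(1))Z$.

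In a planar packing with unit separation, the part of each Voronoi cell within distance $1$ of its centre has area at least $\sqrt3/2$. Equality holds only for the regular hexagon [21]. There are thus at most $(1+o(1))Z$ clusters, and so $\sum(m_j-1)^2=o(Z)$.

The number of clusters is therefore $(1+o(1))Z$, and the area bound is asymptotically saturated. By compactness, all but $o(Z)$ cells are asymptotically regular hexagons. This completes the proof of the Theorem. ∎

It remains to ask whether this crystal is a supersolid. Leggett's variational argument [22] bounds the superfluid fraction by $N^{-1}\int\rho\,|\mathbf e_1+\nabla\phi|^2$, for a bounded phase correction $\phi$. Take $\phi=-\mathbf e_1\cdot(x-x_j)$ on the column centred at $x_j$, cut off within distance $d/3$. The factor $|\mathbf e_1+\nabla\phi|$ vanishes on the columns and is bounded elsewhere, so by (iii) the bound tends to zero. Ref. [2] attributed the loss of coherence to heating during the quench. In the dilute limit the superfluid response vanishes even in the ground state.

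In conclusion, we have derived the triangular order, the equal droplet masses and the linear growth of the droplet number from the three-dimensional energy functional. Part (i) and the inequalities (15) and (16) are independent of the preprint [10], which enters only in identifying the lattice. The Theorem concerns low-energy states, not quench dynamics, and gives asymptotic local order rather than exact periodicity. The threshold $L_0$ is not explicit, so we do not claim that it covers the parameters of [1]. Our proof uses the walls, and the purely harmonic trap is not covered.

---

[1] H. Kadau et al., Nature **530**, 194 (2016).

[2] R. N. Bisset and P. B. Blakie, arXiv:1510.09013.

[3] K.-T. Xi and H. Saito, arXiv:1510.07842.

[4] I. Ferrier-Barbut et al., Phys. Rev. Lett. **116**, 215301 (2016); F. Wächtler and L. Santos, Phys. Rev. A **93**, 061603 (2016); R. N. Bisset et al., Phys. Rev. A **94**, 033619 (2016).

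[5] L. Chomaz et al., arXiv:2201.02672.

[6] D. Baillie and P. B. Blakie, Phys. Rev. Lett. **121**, 195301 (2018); Y.-C. Zhang, F. Maucher and T. Pohl, Phys. Rev. Lett. **123**, 015301 (2019); B. T. E. Ripley, D. Baillie and P. B. Blakie, arXiv:2308.16416.

[7] Y. Luo and A. Stylianou, arXiv:1902.05591; A. Triay, arXiv:1904.10672.

[8] M. Lewin and P. T. Nam, arXiv:2310.03495.

[9] R. L. Frank, M. Lewin and R. Seiringer, arXiv:2507.14012.

[10] OpenAI, *An atomic certificate for triangular-lattice universal optimality*, Theorem 1.2, and *Universal optimality of the triangular lattice*, preprints (September 2026), github.com/openai/math.

[11] C. B. Muratov and T. M. Simon, arXiv:2612.00414; *Crystallization in the two-dimensional liquid drop model*, arXiv:2612.33577.

[12] H. Knüpfer and C. B. Muratov, arXiv:1004.4292; H. Knüpfer and D. Stantejsky, arXiv:2201.02384.

[13] G. M. Graf and D. Schenker, Commun. Math. Phys. **174**, 215 (1995).

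[14] R. Choksi, R. V. Kohn and F. Otto, Commun. Math. Phys. **201**, 61 (1999).

[15] L. Modica, Arch. Ration. Mech. Anal. **98**, 123 (1987).

[16] R. L. Schilling, R. Song and Z. Vondraček, *Bernstein Functions* (de Gruyter, 2012), Theorem 7.3.

[17] J. Kent, Ann. Probab. **6**, 760 (1978).

[18] J. Lu and F. Otto, Commun. Pure Appl. Math. **67**, 1605 (2014); H. Knüpfer and C. B. Muratov, ibid. **67**, 1974 (2014).

[19] H. Cohn and A. Kumar, J. Amer. Math. Soc. **20**, 99 (2007); H. Cohn and M. de Courcy-Ireland, Duke Math. J. **167**, 2417 (2018).

[20] M. Faulhuber and P. Petersen, arXiv:2611.06278.

[21] L. Fejes Tóth, *Lagerungen in der Ebene, auf der Kugel und im Raum* (Springer, 1953), Chap. III.

[22] A. J. Leggett, Phys. Rev. Lett. **25**, 1543 (1970).
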